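\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathrsfs}
\newcommand{\Lo}{\mathscr{L}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fq}{\mathfrak{q}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}[theorem]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[The optimal exponent for the least Chebotarev prime]{The least prime in the Chebotarev density theorem:\\ the optimal exponent for all number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a Galois extension $L/K$ of number fields with $L\neq\Q$, we prove that every conjugacy class of ${\rm Gal}(L/K)$ is the Artin symbol of an unramified degree-one prime $\fp$ of $K$ with $N\fp\le 2d_L+1$. Consequently, the least exponent $B$ for which $N\fp\le d_L^B$ can always be achieved is $\log 7/\log 3=1.7712\ldots$. Kadiri and Wong had obtained $B=310$. The main new tool is a weight, built from a positive definite function on ideal lattices, which is bounded above and whose Mellin transform vanishes at every non-trivial zero of $\zeta_L(s)$. Small discriminants are covered by Fiori's numerical verification. The proof is independent of the recently announced zero-free half-planes. Separately, we show that these give $N\fp\le(1+0.46\log d_L)^8$ for every $L\ne\Q$, and $N\fp<d_L$ for all but three such fields.
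\end{abstract}

\maketitle

\section{Introduction}

Consider a Galois extension $L/K$ of number fields with group $G$, and a conjugacy class $C\subset G$. By the Chebotarev density theorem, the unramified primes $\fp$ of $K$ whose Artin symbol $\sigma_\fp$ equals $C$ have density $|C|/|G|$. We are interested in the least absolute norm $N\fp$ of such a prime, in terms of the absolute discriminant $d_L$ of $L$.

Lagarias and Odlyzko \cite{LO} deduced the bound $N\fp\ll(\log d_L)^2$ from the generalized Riemann hypothesis. Without any hypothesis, Lagarias, Montgomery, and Odlyzko \cite{LMO} found that
\begin{equation}\label{B}
N\fp\le d_L^B\quad\text{for all } L\neq\Q,
\end{equation}
with an absolute constant $B$. For sufficiently large $d_L$, the exponents $40$ and $16$ are due to Zaman \cite{Z} and to Kadiri, Ng, and Wong \cite{KNW}. For all fields, Ahn and Kwon \cite{AK} obtained $B=12\,577$, and Kadiri and Wong \cite{KW} reduced this to $B=310$. In fixed degree, and with ineffective constants, the exponent $\frac12+\varepsilon$ is known for $C=\{1\}$ \cite{GMP}, and more generally when $C$ is a rational equivalence class \cite{CLZ}.

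The situation for large $d_L$ changed in 2026. Following the work \cite{OAI} on Dirichlet $L$-functions, preprints of Cureton and Thorner \cite{CT} and of Liu \cite{Liu} give the zero-free half-planes $\Re s>31/32$ and $\Re s>0.87489$ for every Dedekind zeta function. Such a half-plane bounds $N\fp$ by a constant times a power of $\log d_L$; see Frei, Sofos, and Widmer \cite{FSW}. An asymptotic bound of this kind does not identify the best exponent in \eqref{B}. We determine that exponent, without using any zero-free half-plane.

\begin{theorem}\label{main}
Let $L/K$ be a Galois extension of number fields with $L\ne\Q$. For every conjugacy class $C$ of its Galois group, there is a degree-one prime $\fp$ of $K$ with $N\fp\nmid d_L$, $\sigma_\fp=C$, and
\[
N\fp\le 2d_L+1 .
\]
If $[L:\Q]\ge5$, then $\fp$ can be chosen with $N\fp<d_L$.
\end{theorem}

The bound $2d_L+1$ is attained by $\Q(\sqrt{-3})$ and $\Q(\sqrt5)$, whose least split primes are $7$ and $11$. Since $2d+1\le d^{\log7/\log3}$ for $d\ge3$, with equality at $d=3$, we obtain the following.

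\begin{corollary}
The bound \eqref{B} holds, with $\fp$ unramified and of degree one, for
\[
B=\frac{\log 7}{\log 3}=1.7712\ldots,
\]
and it holds for no smaller $B$.
\end{corollary}

This number appears in Fiori's appendix to \cite{KW} as the worst exponent among the fields he computed. We use his computation for small discriminants. For the other fields of degree at least $3$, we prove a lower bound of Chebyshev's type. It involves Minkowski's constant
\[
V_L=\Big(\frac{\pi}{4}\Big)^{r_2}\frac{n_L^{n_L}}{n_L!},
\]
where $n_L=r_1+2r_2$ is the degree of $L$ and $(r_1,r_2)$ its signature. For an automorphism $\sigma$ of $L$, let $\psi_\sigma(x)$ be the weighted count of the prime powers of its fixed field that have norm at most $x$ and Artin symbol $\sigma$. It is defined in \eqref{Psi}, and normalized so that $\psi_\sigma(x)\sim x$.

\begin{theorem}\label{cheb}
If $n_L\ge3$, $\sigma\in{\rm Aut}(L)$, and $x\ge1$, then
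\[
\psi_\sigma(x)\ge\frac{\lambda_\sigma V_L\,x}{\sqrt{d_L}}-4(\log d_L)^2-n_L(2\log x+6)-\frac{2\delta_\sigma}{1-\beta_1}.
\]
Here $\lambda_\sigma=\frac{n_L}{2n_L-1}$ if $\sigma\ne1$ and $r_2\ge1$, and $\lambda_\sigma=\frac12$ otherwise. Moreover, $\delta_\sigma=1$ if $\sigma$ has even order and $\zeta_L(s)$ has a real zero $\beta_1>1-\frac1{4\log d_L}$. Otherwise $\delta_\sigma=0$, and the last term is absent.
\end{theorem}

To control $\beta_1$ we use a lemma of Stark \cite{St}, which loses a factor $n_L!$. The next estimate makes up for this loss in large degree.

\begin{theorem}\label{real}
Let $L\ne\Q$. If $\zeta_L(\beta)=0$ with $\frac12<\beta<1$, then
\[
(1-\beta)\log\frac1{1-\beta}\ge\Big(\beta-\frac12\Big)\frac{V_L}{\sqrt{d_L}} .
\]
\end{theorem}

This may be compared with the bound $1-\beta\ge d_L^{-11.7}$ of \cite{KW}. We construct our weight and prove Theorem \ref{real} in Section \ref{s2}. Theorems \ref{cheb} and \ref{main} are proved in Section \ref{s3}, which ends with an account of where the ideas come from. In Section \ref{s4}, we make the consequence of a zero-free half-plane explicit for every field.

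\begin{theorem}\label{half}
Let $0<\eta\le\frac17$, and suppose that $\zeta_L(s)\neq0$ for $\Re s>1-\eta$. Then the prime in Theorem \ref{main} can be chosen with
\[
N\fp\le(1+0.46\log d_L)^{1/\eta}.
\]
If $\eta\ge\frac18$, it can also be chosen with $N\fp<d_L$, unless $L$ is $\Q(\sqrt{-3})$, $\Q(\sqrt{-1})$, or $\Q(\sqrt5)$.
\end{theorem}

The main theorem of the preprint \cite{Liu} supplies this hypothesis for every $L$, with $\eta=0.12511>\frac18$. Theorems \ref{main}, \ref{cheb}, and \ref{real} do not depend on it.

\subsection*{Notation}
We write $n=n_L\ge2$, $d=d_L$, $V=V_L$, and $\Lo=\log d$. Minkowski's inequality reads $V\le\sqrt d$. For $n=2,3,4,5,6$, the constant $V$ is at least $\frac\pi2$, $3.53$, $6.57$, $16$, $31$, respectively. For $n\ge3$, its least possible value grows by a factor of at least $\frac\pi4(1+\frac1n)^n>1.8$ from degree $n$ to degree $n+1$. Hence
\begin{equation}\label{V}
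V\ge3.2n\quad(n\ge5),\qquad V\ge31\cdot1.8^{\,n-6}\quad(n\ge6).
\end{equation}
We define $\kappa$ and $\gamma_L$ by $\zeta_L(s)=\kappa\big(\frac1{s-1}+\gamma_L+O(s-1)\big)$. The non-trivial zeros of $\zeta_L(s)$ are denoted by $\rho=\beta+i\gamma$. The Hadamard factorization gives
\begin{equation}\label{zerosum}
\begin{split}
\sum_\rho\Re\frac1{2-\rho}
&=\frac{\Lo+3}2+\frac{r_1}2\Big(\frac{\Gamma'}{\Gamma}(1)-\log\pi\Big)+r_2\Big(\frac{\Gamma'}{\Gamma}(2)-\log2\pi\Big)+\frac{\zeta_L'}{\zeta_L}(2)\\
&\le\frac{\Lo+3}2-0.7n .
\end{split}
\end{equation}

\section{A weight that vanishes at the zeros of $\zeta_L(s)$}\label{s2}

\subsection{Averaging over ideal lattices}
Embed $L$ in $L_\infty=\R^{r_1}\times\mathbb C^{r_2}$, and let $n_j\in\{1,2\}$ be the real dimension of the $j$th factor. For $v\in L_\infty$, put
\[
\|v\|=\sum_jn_j|v_j|,\qquad N(v)=\prod_j|v_j|^{n_j}\le(\|v\|/n)^n .
\]
Let $dv$ be $2^{r_2}$ times Lebesgue measure, and let $\widehat F(w)=\int F(v)e^{-2\pi i{\rm Tr}(vw)}dv$. This measure is self-dual, and $\cO_L$ has covolume $\sqrt d$. Minkowski's body
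\[
\cB=\{v\in L_\infty:\|v\|<n/2\}
\]
has volume $V$, and $N(v)<1$ on $2\cB$.

Let $X$ be the set of lattices $u\mathfrak a$, where $\mathfrak a$ is a fractional ideal, $u\in L_\infty^\times$, and $N(u)N\mathfrak a=1$. It is a compact group, being a quotient of the norm-one id\`ele class group, and we give it the Haar measure of mass one. A non-zero vector $v$ of a lattice $I\in X$ satisfies $N(v)\ge1$. For a Schwartz function $F$ and $t>0$, set
\[
\Theta_F(t)=\int_X\sum_{v\in I\setminus\{0\}}F(t^{1/n}v)\,dI .
\]
The dual of $t^{1/n}I$ is $t^{-1/n}I^{-1}\mathfrak d^{-1}$, where $\mathfrak d$ is the different. Thus Poisson summation gives
\begin{equation}\label{poisson}
F(0)+\Theta_F(t)=\frac1{t\sqrt d}\Big(\widehat F(0)+\Theta_{\widehat F}\Big(\frac1{td}\Big)\Big).
\end{equation}
We also need Hecke's formula
\begin{equation}\label{hecke}
\int_0^\infty\Theta_F(t)t^{s-1}dt=\frac{\zeta_L(s)}{\kappa\sqrt d}\int_{L_\infty}F(v)N(v)^{s-1}dv\qquad(\Re s>1).
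\end{equation}
This is the Euler factorization of Tate's zeta integral \cite{T} for $F\otimes1_{\widehat\cO_L}$. The constant is fixed by comparing residues at $s=1$, using \eqref{poisson}.

\subsection{Choosing the weight}
Put $\lambda=\frac n{2n-1}$ if $r_2\ge1$, and $\lambda=\frac12$ if $r_2=0$.

\begin{lemma}\label{g}
For every $\varepsilon>0$, there is a real smooth function $g$, with compact support in $2\cB$, such that $g(0)=1$, $\widehat g\ge0$, $\widehat g(0)=0$, and
\[
-\int g(v)\log N(v)\,dv\ge\lambda V-\varepsilon,\qquad\int\widehat g(w)\log N(w)\,dw\le2n .
\]
\end{lemma}

\begin{proof}
Order the coordinates so that $v_1$ is complex if $r_2\ge1$, and let
\[
h(v)=V^{-1/2}\frac{v_1}{|v_1|}1_\cB(v),\qquad g_0(v)=\int h(u+v)\overline{h(u)}\,du .
\]
The function $g_0$ is continuous and vanishes outside $2\cB$, with $g_0(0)=1$ and $\widehat g_0=|\widehat h|^2$. As $h$ is odd, $g_0$ is real and even, and $\widehat g_0(0)=0$.

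We first estimate
\[
J=-\int g_0\log N=-\sum_jn_j\iint h(u)\overline{h(v)}\log|u_j-v_j|\,du\,dv .
\]
The terms with $j\ne1$ vanish, since $h$ is odd in the first coordinate. Take $u$ and $v$ independent and uniformly distributed in $\cB$, and put $r=2n_1|u_1|/n$ and $r'=2n_1|v_1|/n$.

If $n_1=2$, then $r$ has density $n(n-1)r(1-r)^{n-2}$ on $[0,1]$. Averaging over the arguments of $u_1$ and $v_1$ shows that $J/V$ is the mean of $\min(r,r')/\max(r,r')$. Therefore
\[
\frac JV=2n^2(n-1)\int_0^1r^2(1-r)^{2n-3}dr=\frac n{2n-1}.
\]
If $n_1=1$, then $r$ has density $n(1-r)^{n-1}$. Averaging over signs shows that $J/V$ is the mean of $-\frac12\log U$, where $U=|r-r'|/(r+r')$. Given $r+r'=S$, the density of $U$ on $[0,1]$ is proportional to $\max\{0,1-S+S^2(1-U^2)/4\}^{n-1}$, which is non-increasing. Hence $J/V\ge-\frac12\int_0^1\log U\,dU=\frac12$. In both cases $J\ge\lambda V$.

Next, we claim that
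\begin{equation}\label{lip}
1-g_0(v)\le6\|v\| .
\end{equation}
The left side is at most the mean, over $u\in\cB$, of
\[
\big(1-1_\cB(u+v)\big)+\Big|\frac{u_1+v_1}{|u_1+v_1|}-\frac{u_1}{|u_1|}\Big| .
\]
The first term vanishes when $\|u\|<\frac n2-\|v\|$, so its mean is at most $2\|v\|$. If $n_1=2$, the second term is at most $2|v_1|/|u_1|$, and $1/|u_1|$ has mean $4$. If $n_1=1$, the second term equals $2$ for $u_1$ in an interval of length $|v_1|$ and vanishes elsewhere, while the density of $u_1$ is at most $1$. In either case its mean is at most $4\|v\|$, which proves \eqref{lip}.

Let $W$ be one of the $n$ real coordinates ($w_j$, $\Re w_j$, or $\Im w_j$) of $w$. Then $W={\rm Tr}(vw)$ for a fixed $v$ with $\|v\|=1$. From
\[
\log(1+W^2)=2\int_0^\infty(1-\cos2\pi\tau W)e^{-2\pi\tau}\frac{d\tau}\tau
\]
and \eqref{lip}, we obtain
\[
\int\widehat g_0(w)\log(1+W^2)\,dw=2\int_0^\infty(1-g_0(\tau v))e^{-2\pi\tau}\frac{d\tau}\tau\le\frac6\pi .
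\]
As $\log^+N(w)\le\sum_W\log(1+W^2)$, it follows that $\int\widehat g_0\log^+N\le6n/\pi<2n$.

Finally, let $\omega$ be an even smooth probability density with compact support in $\delta\cB$. Put $g(v)=c\,(g_0*\omega*\omega)((1+\delta)v)$, with $c$ chosen so that $g(0)=1$. Then $g$ has compact support in $2\cB$, $\widehat g\ge0$, and $\widehat g(0)=0$. As $\delta\to0$, we have $c\to1$ and $g\to g_0$ uniformly, so $-\int g\log N\to J$. Also
\[
\int\widehat g\log N\le n\log(1+\delta)+c\int\widehat g_0\log^+N .
\]
Any sufficiently small $\delta$ therefore gives the lemma.
\end{proof}

With $g$ as in Lemma \ref{g}, our weight and its Mellin transform are
\[
\phi(t)=-\Theta_g(t),\qquad\Phi(s)=\int_0^\infty\phi(t)t^{s-1}dt\quad(\Re s>0).
\]

\begin{proposition}\label{weight}
The weight has the following properties.
\begin{enumerate}
\item[(i)] $\phi(t)\le1$ for all $t>0$, and $\phi(t)=0$ for $t\ge1$.
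\item[(ii)] $\Phi(s)-1/s$ is entire, and $\Phi$ decays faster than any power of $|\Im s|$ in vertical strips. For $\Re s<0$, it is the Mellin transform of $\phi-1$.
\item[(iii)] $\Phi(\rho)=0$ for every non-trivial zero $\rho$, and $\Phi(1)\ge(\lambda V-\varepsilon)/\sqrt d$.
\item[(iv)] $\Phi(s)=1/s+\Phi_0+O(s)$ near $s=0$, with $\Phi_0\ge-\gamma_L-\Lo-2n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $N<1$ on the support of $g$, we have $\phi(t)=0$ for $t\ge1$. By \eqref{poisson},
\begin{equation}\label{dual}
1-\phi(t)=\frac1{t\sqrt d}\,\Theta_{\widehat g}\Big(\frac1{td}\Big)\ge0 .
\end{equation}
This proves (i). As $\widehat g$ is a Schwartz function and $X$ is compact, \eqref{dual} also shows that the smooth function $1-\phi$ vanishes to infinite order at $0$. This gives (ii). By \eqref{hecke} and analytic continuation,
\[
\Phi(s)=-\frac{\zeta_L(s)}{\kappa\sqrt d}\int g(v)N(v)^{s-1}dv\qquad(\Re s>0).
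\]
Hence $\Phi(\rho)=0$. Since $\int g=0$, we also get $\Phi(1)=-d^{-1/2}\int g\log N$, and (iii) follows. Lastly, \eqref{dual} and \eqref{hecke} give
\[
\Phi(s)=-d^{-s}\frac{\zeta_L(1-s)}\kappa\int\widehat g(w)N(w)^{-s}dw,
\]
first for $\Re s<0$ and then for $\Re s<1$. As $\int\widehat g=1$, we find $\Phi_0=-\gamma_L-\Lo-\int\widehat g\log N$, which proves (iv).
\end{proof}

\subsection{Keeping real zeros away from $1$}

\begin{proof}[Proof of Theorem \ref{real}]
For $s>0$, the function $\frac1s-\Phi(s)=\int_0^1(1-\phi(t))t^{s-1}dt$ is positive and log-convex, because $1-\phi\ge0$. Both $\beta$ and $1-\beta$ are zeros of $\Phi$, and
\[
\beta=\frac{2\beta-1}\beta\cdot1+\frac{1-\beta}\beta\cdot(1-\beta).
\]
Therefore
\[
0<\beta\log\frac1\beta\le(2\beta-1)\log(1-\Phi(1))+(1-\beta)\log\frac1{1-\beta}.
\]
Now use $\log(1-\Phi(1))\le-\Phi(1)\le-(V/2-\varepsilon)/\sqrt d$, and let $\varepsilon\to0$.
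\end{proof}

We quote two results of Stark \cite[Lemmas 3 and 8]{St}, valid for all $L\ne\Q$.
\begin{enumerate}
\item[(S1)] $\zeta_L(s)$ has at most one zero with $\beta\ge1-\frac1{4\Lo}$ and $|\gamma|\le\frac1{4\Lo}$. Such a zero is real and simple.
\item[(S2)] If $\zeta_L(\beta)=0$ with $1-\frac1{4\,n!\,\Lo}\le\beta<1$, then $\zeta_F(\beta)=0$ for some quadratic field $F\subset L$.
\end{enumerate}

\begin{lemma}\label{exc}
Suppose that $n=4$ and $d\ge10^8$, or that $n\ge6$ and $d\ge10^7$. Then every real zero $\beta$ of $\zeta_L(s)$ satisfies $\frac1{1-\beta}\le\frac{V\sqrt d}{30}$.
\end{lemma}

\begin{proof}
Assume that $y=\frac1{1-\beta}>\frac{V\sqrt d}{30}$. Then $y>2190$, $\sqrt d<4.6y$, and $\beta-\frac12>0.499$.

Suppose first that $\zeta_F(\beta)=0$ for a quadratic field $F\subset L$. As $d_F\le\sqrt d<4.6y$ and $V_F\ge\pi/2$, Theorem \ref{real} for $F$ gives $\sqrt y<3\log y$. This is false for $y>2190$. So, by (S2), we have $y<4\,n!\,\Lo$.

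For $n=4$, this gives $0.219\sqrt d<96\Lo$, which fails for $d\ge10^8$. For $n\ge6$, we have $y>\sqrt d$, and hence $y/\log y<8\,n!\le n^n$. On the other hand, Theorem \ref{real} for $L$ and \eqref{V} give
\[
\log y\ge0.499\,\frac{yV}{\sqrt d}>\frac{V^2}{61}>15\cdot3^{n-6}.
\]
Thus $\log(y/\log y)\ge0.8\log y>12\cdot3^{n-6}>n\log n$, a contradiction.
\end{proof}

\section{Bounding the least prime - Proof of Theorems \ref{main} and \ref{cheb}}\label{s3}

\subsection{Detecting the least prime}
For $\sigma\in{\rm Aut}(L)$, let $P(\sigma)$ be the least rational prime $p\nmid d$ for which some prime $\fP\mid p$ of $L$ satisfies
\[
\sigma(\alpha)\equiv\alpha^p\pmod\fP\quad\text{for all }\alpha\in\cO_L .
\]
If $\sigma\in C$, then $\fp=\fP\cap\cO_K$ has norm $p$ and Artin symbol $C$. So it suffices to bound $P(\sigma)$.

Let $m$ be the order of $\sigma$ and $E$ its fixed field. Let $\chi$ run over the characters of ${\rm Gal}(L/E)=\langle\sigma\rangle$. The functions $L(s,\chi)$ are Hecke $L$-functions, entire for $\chi\ne1$, and their product is $\zeta_L(s)$. Define
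\begin{equation}\label{Psi}
\Psi_\sigma(s)=-\sum_\chi\overline\chi(\sigma)\frac{L'}L(s,\chi)=\sum_{q\ge1}\frac{\Lambda_\sigma(q)}{q^s},\qquad\psi_\sigma(x)=\sum_{q\le x}\Lambda_\sigma(q).
\end{equation}
Let $\fq$ be a prime of $E$, with ramification index $e$ in $L$. By orthogonality, it contributes $(m/e)\log N\fq$ to $\Lambda_\sigma(N\fq^k)$ if $\sigma$ lies in the $k$th power of its Frobenius coset, and nothing otherwise. Thus $0\le\Lambda_\sigma(q)\le n\Lambda(q)$, where $\Lambda$ is the von Mangoldt function. Moreover, $\Lambda_\sigma(p)=0$ for the primes $p<P(\sigma)$ not dividing $d$.

By Dusart \cite[Corollary 4.5]{D}, the usual Chebyshev functions satisfy $\psi(x)-\theta(x)<1.0001\sqrt x+1.78x^{1/3}$ for $x>0$. Therefore
\begin{equation}\label{upper}
P(\sigma)>x\quad\Longrightarrow\quad\psi_\sigma(x)\le n\big(1.0001\sqrt x+1.78x^{1/3}+\Lo\big).
\end{equation}

\subsection{Non-identity case}

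\begin{proof}[Proof of Theorem \ref{cheb} for $\sigma\ne1$]
We begin with the functional equation of $\Psi_\sigma$. The function $L(s,\chi)$ is completed by the factor
\[
A(\chi)^{s/2}\,\Gamma_\R(s)^{n_E-b(\chi)}\,\Gamma_\R(s+1)^{b(\chi)},
\]
where $A(\chi)=d_EN\mathfrak f_\chi$ and $\Gamma_\R(s)=\pi^{-s/2}\Gamma(s/2)$. Here $b(\chi)$ counts the complex places of $E$ and the real places at which $\chi$ is odd. Put
\[
c=\sum_\chi\overline\chi(\sigma)\log A(\chi),\qquad\nu=-\sum_\chi\overline\chi(\sigma)b(\chi).
\]
By orthogonality, $\nu=0$ if $m\ge3$, while for $m=2$ it is the number of real places of $E$ that ramify in $L$. So $0\le\nu\le n/2$. Also $c=\sum_\fq a_\fq(\sigma^{-1})\log N\fq$, where $a_\fq$ is the Artin character at $\fq$. This character is non-positive away from the identity \cite[Chapter VI, \S\S2--3]{Se}. Together with $\sum_\chi\log A(\chi)=\Lo$, this gives $-\Lo\le c\le0$. Taking logarithmic derivatives of the functional equations, and using the reflection formula for $\Gamma'/\Gamma$, we get
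\begin{equation}\label{fe}
\Psi_\sigma(s)=c-\frac{\nu\pi}{\sin\pi s}-\Psi_{\sigma^{-1}}(1-s).
\end{equation}

By Proposition \ref{weight}(i) and Mellin inversion,
\[
\psi_\sigma(x)\ge\sum_q\Lambda_\sigma(q)\phi(q/x)=\frac1{2\pi i}\int_{(2)}\Psi_\sigma(s)\Phi(s)x^sds .
\]
We move the line of integration to $\Re s=-\frac12$, crossing as usual at heights $\pm T$ where $\Psi_\sigma(s)\ll_L\log^2T$. The poles of $\Psi_\sigma$ in $0<\Re s<1$ are simple and lie at zeros of $\zeta_L(s)$, so $\Phi$ cancels all of them. Hence
\[
\psi_\sigma(x)\ge x\Phi(1)+R(\Psi_\sigma),\quad\text{where}\quad
R(F)=\operatorname*{Res}_{s=0}F(s)\Phi(s)x^s+\frac1{2\pi i}\int_{(-1/2)}F(s)\Phi(s)x^sds .
\]
We evaluate $R$ on the three terms of \eqref{fe}. For the first two, $R$ equals the integral along $\Re s=\frac12$, where $\frac\pi{\sin\pi s}=\int_0^\infty\frac{u^{-s}}{1+u}du$. Since $c\le0$ and $\nu\ge0$, Proposition \ref{weight}(i) gives
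\[
R(c)=c\,\phi(1/x)\ge-\Lo,\qquad
R\Big(\frac{-\nu\pi}{\sin\pi s}\Big)=-\nu\int_0^x\frac{\phi(u/x)}{1+u}du\ge-\frac n2\log(1+x).
\]
For the third term, we have
\[
-\Psi_{\sigma^{-1}}(1-s)=\frac1s+\gamma_L-\cD+O(s),\qquad\cD=\sum_{\chi\ne1}(1-\chi(\sigma))\frac{L'}L(1,\chi)\in\R .
\]
On $\Re s=-\frac12$ we integrate its Dirichlet series term by term. By Proposition \ref{weight},
\[
R\big(-\Psi_{\sigma^{-1}}(1-s)\big)=\log x+\Phi_0+\gamma_L-\cD+\sum_q\frac{\Lambda_{\sigma^{-1}}(q)}q\Big(1-\phi\Big(\frac1{qx}\Big)\Big)\ge-\Lo-2n-\cD .
\]
Adding these bounds and letting $\varepsilon\to0$, we arrive at
\begin{equation}\label{key}
\psi_\sigma(x)\ge\frac{\lambda Vx}{\sqrt d}-2\Lo-2n-\frac n2\log(1+x)-\cD .
\end{equation}

It remains to bound $\cD$. For $\chi\neq1$, the Hadamard factorization gives
\[
\frac{L'}L(1,\chi)=\frac{L'}L(2,\chi)+\sum_{L(z,\chi)=0}\frac1{(1-z)(2-z)} .
\]
The first term has modulus at most $-n_E\frac{\zeta'}\zeta(2)<0.57n_E$. The trivial zeros have multiplicity at most $n_E$, so they contribute at most $n_E$. A non-trivial zero with $|1-\rho|\ge\frac1{4\Lo}$ satisfies
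\[
\frac1{|1-\rho||2-\rho|}\le\frac{1+4\Lo}{|2-\rho|^2}\le(1+4\Lo)\Re\frac1{2-\rho}.
\]
By (S1), the only other possible zero is a simple real zero $\beta_1$ of $\zeta_L(s)$. If $L(\beta_1,\chi)=0$, then $L(\beta_1,\overline\chi)=0$, so $\chi$ is real. For $\chi\ne1$ this forces $m$ to be even. As $n\ge3$, the right side of \eqref{zerosum} is at most $\frac12\Lo-0.2n$. Summing over $\chi\neq1$, with $|1-\chi(\sigma)|\le2$, we obtain
\[
\cD\le3.14n+(1+4\Lo)(\Lo-0.4n)+\frac{2\delta_\sigma}{1-\beta_1}\le4\Lo^2-2\Lo+3n+\frac{2\delta_\sigma}{1-\beta_1}.
\]
Inserting this in \eqref{key} proves the theorem for $\sigma\ne1$.
\end{proof}

\subsection{Identity case}
For $\sigma=1$ the constant $c$ is positive, and the preceding argument fails. We work instead with a finite set of algebraic integers. The next lemma rests on the conformal balancing argument of Szeg\H o and Hersch (see \cite{H}).

\begin{lemma}\label{energy}
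Let $\mu$ be a compactly supported measure on $L_\infty$ of mass $M>0$. Suppose that, for each $j$, the integral $\int\log^+\frac1{|v_j-z|}\,d\mu(v)$ is bounded in $z$. Then there is a bounded real function $f$ with $\int f\,d\mu=0$, $\int f^2d\mu=1$, and
\[
-\iint f(u)f(v)\log N(u-v)\,d\mu(u)d\mu(v)\ge\frac M2 .
\]
\end{lemma}

\begin{proof}
Fix $j$. For $z$ in the $j$th factor of $L_\infty$ and $r>0$, consider
\[
\int\log\frac{|v_j-z|^2+r^2}r\,d\mu(v).
\]
This tends to $+\infty$ as $r+|z|\to\infty$. By hypothesis, it also does so as $r\to0$, uniformly in $z$. So it attains a minimum at some $(z,r)$. The vanishing of its gradient there says that
\[
Y_j(v)=\frac{\big(2r(v_j-z),\ |v_j-z|^2-r^2\big)}{|v_j-z|^2+r^2}
\]
satisfies $\int Y_j\,d\mu=0$. The map $Y_j$ takes values in the unit sphere of $\R^{n_j+1}$, and $t=Y_j(u)\cdot Y_j(v)$ satisfies
\[
1-t=\frac{2r^2|u_j-v_j|^2}{(|u_j-z|^2+r^2)(|v_j-z|^2+r^2)} .
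\]
Hence, for any bounded real $f$ with $\int f\,d\mu=0$,
\[
\mathcal E_j(f):=-n_j\iint f(u)f(v)\log|u_j-v_j|\,d\mu\,d\mu=-\frac{n_j}2\iint f(u)f(v)\log(1-t)\,d\mu\,d\mu .
\]
On $[-1,1)$, the polynomials $\sum_{k\le\ell}t^k/k$ converge to $-\log(1-t)$, and they are dominated by the integrable function $1+|\log(1-t)|$. Expand them in Chebyshev polynomials if $n_j=1$, and in Legendre polynomials if $n_j=2$. All coefficients are non-negative, as this holds for each $t^k$. By the addition theorem, each basis polynomial is a positive definite kernel on the sphere, so we may discard all terms but the linear one. As $\ell\to\infty$, its coefficient tends to that of $-\log(1-t)$, which is $2$ if $n_j=1$ and $\frac32$ if $n_j=2$. Therefore
\[
\mathcal E_j(f)\ge\frac{n_j+1}2\Big|\int fY_j\,d\mu\Big|^2\ge0 .
\]
Some coordinate $y$ of $Y_1$ has $\int y^2d\mu\ge M/(n_1+1)$. For $f=y/(\int y^2d\mu)^{1/2}$, we get $\sum_j\mathcal E_j(f)\ge\mathcal E_1(f)\ge M/2$.
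\end{proof}

\begin{proof}[Proof of Theorem \ref{cheb} for $\sigma=1$]
Here $\psi_1(x)=\sum_{N\fP^k\le x}\log N\fP$, the sum being over prime powers of $L$. Let $M=\lceil Vx/\sqrt d\rceil$, so that $M\le2x$. The body $x^{1/n}\cB$ has volume $Vx$. Averaging over its translates, we find one that contains a set $A$ of $M$ elements of $\cO_L$.

A difference $\xi$ of two distinct elements of $A$ has $\|\xi\|<nx^{1/n}$, so $1\le N(\xi)<x$. By the inequality of the means, any $n-1$ conjugates of $\xi$ have a product of modulus less than $3x$. Hence $|\xi_j|>\frac1{3x}$ for all $j$.

Put $\delta=\frac1{6Mx}$. For $\alpha\in A$, let $\mu_\alpha$ be the uniform probability measure on the segment $\{\alpha+\tau:0\le\tau\le\delta\}$. Apply Lemma \ref{energy} to $\mu=\sum_\alpha\mu_\alpha$, and write $f_\alpha=\int f\,d\mu_\alpha$, so that $\sum f_\alpha^2\le1$. We bound the double integral in that lemma from above.

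On a single segment the kernel is $-n\log|\tau-\tau'|\ge0$, and its mean over $\tau'$ is at most $n(1+\log\frac2\delta)$. Since $2f(u)f(v)\le f(u)^2+f(v)^2$, the pairs $u,v$ lying on the same segment contribute at most $n(1+\log(24x^2))$ in total.

If $u$ and $v$ lie on the segments of $\alpha\ne\alpha'$, then $|\log N(u-v)-\log N(\alpha-\alpha')|\le n/M$. Replacing one logarithm by the other thus costs at most $\frac nM(\int|f|\,d\mu)^2\le n$. It follows that
\[
\frac M2-n(2\log x+6)\le-\sum_{\alpha\ne\alpha'}f_\alpha f_{\alpha'}\log N(\alpha-\alpha').
\]
On factoring the ideals $(\alpha-\alpha')$, the right side becomes
\[
\sum_{N\fP^k\le x}(\log N\fP)\bigg(\sum_\alpha f_\alpha^2-\sum_{a\bmod\fP^k}\Big(\sum_{\alpha\equiv a}f_\alpha\Big)^2\bigg)\le\psi_1(x).
\]
This gives
\begin{equation}\label{id}
\psi_1(x)\ge\frac{Vx}{2\sqrt d}-n(2\log x+6),
\end{equation}
and completes the proof of Theorem \ref{cheb}.
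\end{proof}

\subsection{Quadratic case}\label{quad}
Let $n=2$, and let $D=\pm d$ be the discriminant. The character $(\frac D\cdot)$ takes the value $-1$ at some positive integer below $d$, and hence at a prime below $d$. So $P(\sigma)<d$ for $\sigma\neq1$. For $\sigma=1$, consider the integer
\[
\frac{D-1}4\ \text{ if }D\equiv1\bmod4,\qquad\frac D4-1\ \text{ if }D\equiv8\bmod16,\qquad\frac D4-4\ \text{ if }D\equiv12\bmod16 .
\]
All its prime factors split in $L$. Its modulus lies strictly between $1$ and $d$, unless $D=-3,-4,5,8,12$. In these five cases, $P(1)=7,5,11,7,11$, respectively. Thus $P(\sigma)\le2d+1$ for all quadratic fields, and $P(\sigma)<d$ unless $D\in\{-3,-4,5\}$.

\subsection{Numerical results}
Fiori \cite[Appendix]{KW} computed $P(\sigma)$ for all automorphisms of all fields of small discriminant. His table of worst cases contains the following statement.
\begin{enumerate}
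\item[(F)] Let $d_0=10^{10}$ for $n\le3$, $d_0=10^8$ for $n=4$, and $d_0=10^7$ for $n\ge5$. If $16<d\le d_0$, then $P(\sigma)\le d^{0.81}$. The fields $L\neq\Q$ with $d\le16$ are quadratic.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{main}]
By Section \ref{quad} and (F), we may assume that $n\ge3$ and $d>d_0$. Let $a=1$ if $n\ge5$, and $a=2$ otherwise. Since $P(\sigma)\nmid d$, it is enough to show that $P(\sigma)\le ad$.

Suppose that $P(\sigma)>x=ad$. If $\delta_\sigma=1$, then $n$ is even, so Lemma \ref{exc} applies. Combining Theorem \ref{cheb} with \eqref{upper}, and dividing by $\sqrt d$, we obtain
\begin{equation}\label{final}
\Big(a\lambda_\sigma-\frac{\delta_\sigma}{15}\Big)V\le n\Big(1.0001\sqrt a+\frac{1.78a^{1/3}}{d^{1/6}}+\frac{3\Lo+7.4}{\sqrt d}\Big)+\frac{4\Lo^2}{\sqrt d}.
\end{equation}
The right side decreases for $d\ge d_0$, so we may evaluate it at $d_0$. For $n\ge5$, we bound the left side by \eqref{V}. For $n=4$, the coefficient of $V$ is at least $1$ if $\delta_\sigma=0$, and equals $\frac87-\frac1{15}>1$ if $\delta_\sigma=1$ and $r_2\ge1$. In the remaining quartic case, the left side is $\frac{14}{15}\cdot\frac{32}3>9$. The outcome is as follows.
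\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|l|c|c|c|c|}
\hline
Case&$a$&$d_0$&Left side at least&Right side at most\\ \hline
$n\ge5$&$1$&$10^7$&$1.38n$&$1.14n+0.33$\\
$n=4$&$2$&$10^8$&$6.57$&$6.24$\\
$n=3$, $r_2=0$&$2$&$10^{10}$&$4.5$&$4.42$\\ \hline
\end{tabular}
\end{center}
Each row contradicts \eqref{final}.

There remains the case $n=3$, $r_2=1$, in which necessarily $\sigma=1$. An unramified prime $p\le x$ then has no factor of degree one, so it is inert. At most $3\Lo/\log2<5\Lo$ primes of $L$ divide $d$. Hence
\[
\psi_1(x)\le(x^{1/3}+5\Lo)\log x<\sqrt d
\]
for $x=2d$ and $d>10^{10}$. But \eqref{id} gives $\psi_1(x)>3\sqrt d$. This contradiction finishes the proof.
\end{proof}

\subsection{The main ideas and their sources}
\leavevmode

\noindent(i) In \cite{LMO,Z,KNW,AK,KW}, the sum over zeros is estimated by zero-free regions and the Deuring--Heilbronn phenomenon. Here the weight depends on $L$ and removes that sum. The device of putting a factor $\zeta(s)$ into the weight goes back to Chebyshev, and its ad\`elic form is used by Connes \cite{Co}.

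\noindent(ii) Our weight may take large negative values, but only the bound $\phi\le1$ is needed, because all local terms of the explicit formula have the same sign when $\sigma\ne1$. Positivity arguments of a similar kind occur in Zimmert's regulator bounds \cite{Zi} and in the work of Bourgain, Clozel, and Kahane \cite{BCK}.

\noindent(iii) The closest earlier approach that avoids zeros is that of \cite{GMP,CLZ}. It compares coefficient sums of two $L$-functions, and is restricted to unions of rational equivalence classes. Working with $\zeta_L(s)\Psi_\sigma(s)$ removes this restriction.

\section{An explicit bound from a zero-free half-plane}\label{s4}

\begin{proof}[Proof of Theorem \ref{half}]
We use the explicit formula in the classical way (cf.\ \cite{LO}). Put $z=1+0.46\Lo$ and $x=z^{1/\eta}\ge z^7$. If $d\le16$, then $P(\sigma)\le16<z^7$ by Section \ref{quad}. If $16<d\le10^7$, then (F) suffices, since $e^{0.81\Lo/7}\le z$ for $0\le\Lo\le\log10^7$ by convexity. So we assume that $d>10^7$ and $P(\sigma)>x$. Then $z>8.4$ and $1/\eta<\frac12\log x$.

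Take the weight $w(u)=2(1-u/x)(1-1/u)$ on $[1,x]$, whose Mellin transform is the entire function
\[
k(s)=\frac{2(x^s-x^{-1})}{s(s+1)}+\frac{2(1-x^{s-1})}{s(s-1)} .
\]
We have $k(1)\ge x-3\log x$ and $\sum_{j\ge0}k(-j)\le2\log x$. In the integral of $\Psi_\sigma(s)k(s)$, move the contour to the far left. Since $0\le w\le2$ and the trivial zeros of $\zeta_L(s)$ have multiplicity at most $n$, this gives
\begin{equation}\label{ef}
x-\sum_\rho|k(\rho)|\le2\psi_\sigma(x)+(2n+3)\log x\le2.4n\sqrt x .
\end{equation}
The last step uses \eqref{upper}, $\Lo<2.2z$, and $x\ge z^7>8.4^7$.

Let
\[
Q(\rho)=\Re\frac1{2-\rho}+\Re\frac1{1+\rho}=\frac{3\big((2-\beta)(1+\beta)+\gamma^2\big)}{|2-\rho|^2|1+\rho|^2}.
\]
This is invariant under $\rho\mapsto1-\overline\rho$, and \eqref{zerosum} gives $0\le\sum_\rho Q(\rho)\le\Lo+3-1.4n$. In particular, $n\le2z$ and $\sum_\rho Q(\rho)\le\Lo+0.2\le2.2z$. The zeros with $\beta>\frac12$ carry at most half of this sum. From
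\[
\frac{|2-\rho|}{|\rho|}\le\frac{2-\beta}\beta,\qquad\frac{|2-\rho||1+\rho|}{(2-\beta)(1+\beta)+\gamma^2}\le\frac3{2\sqrt{(2-\beta)(1+\beta)}},
\]
we get
\[
\frac2{|\rho(\rho+1)|}\le H(\beta)Q(\rho),\qquad H(\beta)=\frac1\beta\sqrt{\frac{2-\beta}{1+\beta}} .
\]
By hypothesis, $\eta\le\beta\le1-\eta$. Thus $|1+\rho|/|1-\rho|\le1+2/\eta$ and $H(\beta)\le\sqrt2/\eta$, so
\[
|k(\rho)|\le\Big(x^\beta+3+\frac4\eta\Big)H(\beta)Q(\rho)\le\big(x^\beta H(\beta)+2\log^2x\big)Q(\rho).
\]
Here $2\log^2x\le0.3\sqrt x$. The function $x^\beta H(\beta)$ increases on $[\eta,1-\eta]$, while $H(\frac12)=2$ and $H(1-\eta)\le H(\frac67)<0.916$. Treating $\beta>\frac12$ and $\beta\le\frac12$ separately, we find
\[
\sum_\rho|k(\rho)|\le\Big(\frac{0.458x}z+2.3\sqrt x\Big)(\Lo+0.2)\le x-\frac{0.9x}z+5.1z\sqrt x .
\]
Together with \eqref{ef} and $n\le2z$, this gives $0.9\sqrt x\le10z^2$. But $\sqrt x\ge z^{7/2}>24z^2$, a contradiction. Hence $P(\sigma)\le z^{1/\eta}$.

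For the last assertion, Theorem \ref{main}, Section \ref{quad}, and (F) leave only the fields with $n\in\{3,4\}$ and $d>10^8$. For these, $P(\sigma)\le(1+0.46\Lo)^8<d$.
\end{proof}

\end{document}
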